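# Polynomial gradient flows do not oscillate, and the almost-sure outcome of replicator dynamics in every potential game

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that in every finite potential game, replicator dynamics converges from almost every initial condition, exponentially fast, to a local maximum of the potential. The limit is a strict pure equilibrium unless the game has exact payoff ties. No genericity is assumed. It follows that the dynamics has a full set of analytic invariants on an open set of full measure, and that its average-case performance is computable. The main tool is the semialgebraic case of the finiteness conjecture for gradient flows, which we prove in all dimensions: every bounded trajectory of a polynomial gradient flow lies in a Hardy field.

## 1. Introduction

In a finite potential game, a unilateral deviation changes the deviator's payoff by the change in a common function $\Phi$. The class includes all congestion games and all identical-interest games. Extend $\Phi$ multilinearly to the product $\Delta$ of the players' simplices. Replicator dynamics is

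$$\dot x_{ia}=x_{ia}\big(\partial_{ia}\Phi(x)-\Phi(x)\big).\tag{1.1}$$

Panageas and Piliouras [PP] asked whether (1.1) settles down, where it goes from a random start, how many invariants it has, and whether its regions of attraction can be computed.

**Previous results.** For linear congestion games and network coordination games, [PP] proved that every trajectory converges, and that almost every limit is a *weakly stable* equilibrium in the sense of [KPT]. Convergence to a point in all potential games follows from Łojasiewicz's theorem [Ło] and Akin's square-root substitution [Ak]; we do not claim it as new. Almost-sure purity of the limit was known for generic congestion games [KPT] and, in discrete time, for two-player coordination games without ties [MPP].

These almost-sure results rest on linearization, which cannot detect degenerate saddles. For example, let three players choose signs and all receive their product. The uniform profile is a weakly stable saddle with zero Jacobian. Avoidance of degenerate saddles is known under additional hypotheses on the leading Taylor term [N1].

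Basins are known explicitly for $2\times2$ coordination games and stars [PP], and inner approximations are given in [Hi]. In general bimatrix games, basin probabilities can be noncomputable [N3].

**New results.** Call $q\in\Delta$ a *plateau equilibrium* if $\Phi$ is constant on the face spanned by the supports of $q$, and every unused action earns strictly less than the used ones. Such a point is a Nash equilibrium and a local maximum of $\Phi$. If no unilateral deviation from a pure profile leaves $\Phi$ unchanged, it is a strict pure equilibrium.

**Theorem 1.** *In every finite potential game:*

**(a)** *Along every trajectory of (1.1), every polynomial in $x(t)$ is eventually monotone.*

**(b)** *From an open set of initial conditions of full measure, $x(t)$ converges exponentially fast to a plateau equilibrium.*

**(c)** *On this set the limit depends analytically on the initial condition. Unless $\Phi$ is constant, the set carries $\dim\Delta-1$ analytic invariants with everywhere independent differentials.*

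**(d)** *There is an algorithm that, given a rational $\Phi$, computes the following to any precision, for a uniformly random start: the probability of converging to any given pure profile, and the expected limit value of any rational polynomial, such as social welfare.*

The obstacle to (b) is that an action might nearly die out and then recover, infinitely often. Excluding this leads to a well-known problem.

Kurdyka, Mostowski and Parusiński [KMP] proved Thom's conjecture that a convergent analytic gradient trajectory has a limiting secant. The stronger *finiteness* or *non-oscillation conjecture*, attributed to Moussu and stated in [KMP], says that the trajectory enters and leaves a subanalytic set only finitely often. It was known in dimension two and in special cases in dimension three [KMP, Sa, GS], and is reported as open in [N2]. We prove its semialgebraic case.

**Theorem 2.** *Let $F$ be a real polynomial on $\mathbb R^n$, and let $x(t)$, $t\ge0$, be a bounded solution of $\dot x=\nabla F(x)$. Then the coordinates of $x$ lie in a Hardy field. In particular, $x(t)$ is eventually inside or eventually outside each semialgebraic set, and if $x$ is nonconstant then its unit tangent $\dot x/|\dot x|$ converges.*

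To prove this we allow time-dependent coefficients, so that the class of equations is stable under moving translations and dilations. We show that bounded solutions converge (§3), and that every nonzero solution has a leading term (§4). If subtracting leading terms never exhausted the solution, we could build a field extension forbidden by a theorem of Aschenbrenner, van den Dries and van der Hoeven (§5). Sections 6 and 7 prove Theorem 1.

## 2. Tools

In an ordered field containing $\mathbb R$, write $u\preceq v$ or $u=O(v)$ if $|u|\le C|v|$ for some real $C$. Write $u\prec v$ or $u=o(v)$ if this holds for every real $C>0$. The relations $\asymp$ and $\sim$ have their usual meanings. *Bounded* means $\preceq1$.

### 2.1 The Hardy field

A Hardy field is a field of germs of real functions at $t=+\infty$ that is closed under differentiation. Its elements have eventually constant sign and are eventually monotone.

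We use one deep external result. Every Hardy field has a differentially algebraic Hardy field extension that is *H-closed* ([ADH2]; see also [ADH3, §1]). An H-closed field has no proper differentially algebraic H-field extension with the same constants [ADH1, Theorem 16.0.3]. Applying this to $\mathbb R(t)$ gives a Hardy field $H\supseteq\mathbb R(t)$ with the following properties.

- **(H1)** $H$ is real closed, and closed under $\exp$, $\log$ and antiderivatives.
- **(H2)** Every finite subset of $H$ lies in a real closed differential subfield of finite transcendence degree over $\mathbb R$.
- **(H3)** Let $K$ be an ordered differential field extension of $H$ of finite transcendence degree, with constant field $\mathbb R$, in which $u>\mathbb R$ implies $u'>0$. Then $K=H$.

Let $I\subset H$ be the set of germs integrable at infinity. It is a convex real subspace containing the derivative of every bounded germ. Each element of $I$ is $\prec$ each element of $H\setminus I$.

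Write $R^\dagger=R'/R$. For positive $R,S\in H$:

- $R\asymp S$ if and only if $R^\dagger-S^\dagger\in I$;
- $R\prec S$ implies $R^\dagger<S^\dagger$;
- $R^\dagger R^c\in I$ whenever $R^c\prec1$.

We also use l'Hôpital's rule: if $u\preceq v$ and $v\not\asymp1$, then $u'\preceq v'$.

**Lemma 3.**

**(a)** *Let $\mathfrak G$ be a proper convex subgroup of $(H^{>0},\cdot)$ containing $\mathbb R^{>0}$, and let $0<a\notin I$. Then there are $B>\mathfrak G$ and $g\in\mathfrak G$ with $B^\dagger\le ag$.*

**(b)** *Let $E\ni t$ be a subfield as in (H2). There is a positive $\kappa\in I$ such that $u'\prec\kappa$ for every bounded $u$ in the real closure $E_1$ of $E(\kappa,\kappa')$.*

*Proof.* Call a sequence of positive germs $B_j\succ1$ *descending* if $B_{j+1}\prec B_j^c$ for all real $c>0$. Its terms are algebraically independent over $\mathbb R$, since distinct monomials have distinct orders of growth. So a field as in (H2) contains no infinite descending sequence.

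(a) Otherwise, take $B_0>\mathfrak G$ and put $B_{j+1}=B_j^\dagger/a>\mathfrak G$. Since $B_j^\dagger B_j^{-c}\in I$, this sequence is descending. It lies in the differential field generated by $a$ and $B_0$, a contradiction.

(b) By the opening remark, there is a positive $\ell\succ1$ in $E$ such that each infinitesimal of $E$ is $O(\ell^{-c})$ for some $c>0$. Put

$$\tau=\log\ell,\qquad \eta=\tau\log\tau\,(\log\log\tau)^2,\qquad \kappa=\tau'/\eta\in I.$$

Since $\tau'\in E$, we have $E(\kappa,\kappa')=E(\eta,\xi)$, where $\xi=\eta^\dagger/\tau'\sim1/\tau$. Terms $a\eta^i\xi^j$ with $a\in E^\times$ and different $(i,j)$ have different orders of growth. Hence every nonzero element of $E_1$ is $\asymp a\eta^p\tau^q$ with $a\in E$ and $p,q\in\mathbb Q$.

Every infinitesimal of $E_1$ is therefore $O((\log\tau)^{-c})$ for some $c>0$. Its derivative is $O\big(\tau'/(\tau(\log\tau)^{1+c})\big)$, which is $\prec\kappa$. Every bounded element is a real number plus an infinitesimal. ∎

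### 2.2 Semialgebraic geometry

We use the standard theory over real closed fields [BCR], including Tarski's transfer principle. A first-order statement about ordered fields with parameters in $H$ holds in $H$ exactly when it holds in $\mathbb R$ for all large $t$. Also, a semialgebraic function that is $O(1)$ at every point is bounded by a single real constant, as one sees by considering its supremum.

**Germ fields.** Suppose we have a nested family of nonempty open subsets of $H^k$ such that every semialgebraic set contains or misses some member. "For all close $s$" means for all $s$ in some member.

The germs of semialgebraic functions along this family form a real closed field $K$, the real closure of $H(s_1,\dots,s_k)$. A first-order statement holds in $K$ exactly when it holds for all close $s$.

The field $K$ has commuting derivations $\partial/\partial s_a$ and $\partial$, where $\partial$ is $d/dt$ with $s$ held fixed. Each $u\in K$ is a simple root of a polynomial over $H[s]$. By the implicit function theorem it is represented by a $C^1$ function of $(t,s)$, and these derivations give its partial derivatives. For close $s\in H^k$,

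$$u(s)'=(\partial u)(s)+\nabla u(s)\cdot s'.\tag{2.1}$$

**Preparation.** We use the following theorem [DS]. For a semialgebraic function $u(z,y)$ on $\mathbb R^k\times\mathbb R$, there is a finite semialgebraic partition such that, on each piece, $|u|$ is within a factor $2$ of $a(z)|y-y_0(z)|^q$. Here $q\in\mathbb Q$, the functions $a,y_0$ are semialgebraic, and $y\ne y_0(z)$ on the piece. By transfer, this holds over every real closed field $\mathbb K\supseteq\mathbb R$.

**Lemma 4.** *For semialgebraic $u$ on $\mathbb K^k$, there is a nonempty, closed, nowhere dense semialgebraic set $Y$ off which $u$ is smooth and $|\nabla u(s)|\operatorname{dist}(s,Y)\preceq|u(s)|$.*

*Proof.* Prepare each partial derivative with respect to its own variable. Let $Y$ contain the nonsmooth locus, the boundaries of the pieces, the graphs of the centres $y_0$, and the boundaries of the sign sets of $u$ and its partial derivatives.

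On a coordinate segment about $s$ of half-length $\frac12\operatorname{dist}(s,Y)$, the corresponding derivative has constant sign and varies by a bounded factor. Since $u$ does not change sign there, the estimate follows. ∎

The next lemma is a uniform Łojasiewicz inequality. Its proof uses the talweg of D'Acunto and Kurdyka [DK].

**Lemma 5.** *Given a dimension and a degree bound, there are $N,C\in\mathbb N$ and a rational $c\in(0,1)$ with the following property. Let $f$ be a polynomial over $\mathbb K$ within these bounds, $M$ the unit ball or unit sphere, and $\gamma$ the gradient of $f$ along $M$. There are $v_1,\dots,v_N\in\mathbb K$ and $A_1,\dots,A_N>0$ such that, for each $p\in M$, some $u=|f(p)-v_j|$ is zero or satisfies*

$$u\le C|\gamma(p)|\min(u/A_j,\,A_j/u)^c.$$

*In particular, $\min_j|f(p)-v_j|\le C|\gamma(p)|$.*

*Proof.* By transfer, take $\mathbb K=\mathbb R$. For $v\in f(M)$, choose $p(v)$ minimizing $|\gamma|$ on $\{f=v\}$, semialgebraically in $v$ and the coefficients. Differentiating $f(p(v))=v$ gives $1/|\gamma|\le|p'(v)|$ on that whole level. The coordinates of $p(v)$ have boundedly many monotone pieces, so $\int|p'|$ is uniformly bounded.

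By preparation, $f(M)$ splits into boundedly many points and open intervals. We include the points among the $v_j$. On each interval $J$, $|p'|$ is comparable to $a|v-v_0|^q$ with $v_0\notin J$. Let $\alpha<\beta$ be the extreme values of $|v-v_0|$ on $\bar J$. The length bound gives the following.

- If $\beta\le2\alpha$, then $|p'|\le C/|J|$. Take $v_j$ to be an endpoint of $J$ and $A_j=|J|$.
- If $\beta>2\alpha$ and $q\ne-1$, take $v_j=v_0$. Then $u|p'|\le C(u/A_j)^{q+1}$, with $A_j=\beta$ for $q>-1$ and $A_j=\alpha$ for $q<-1$.
- If $\beta>2\alpha$ and $q=-1$, then $a\log(\beta/\alpha)\le C$. The pairs $(\beta/\alpha,a)$ that occur form a semialgebraic set, so $a\le C(\alpha/\beta)^c$ for some uniform $c>0$. Take $v_j=v_0$ and $A_j=\beta$. ∎

Call an index $i$ *near* $p$ if $|f(p)-v_i|\le2\min_j|f(p)-v_j|$. Given positive $B_j$ with $B_i-B_j\preceq v_i-v_j$ for all $i,j$, define

$$\Psi(v)=\sum_j\frac{u_j}{\tilde u_j}(1+w_j),\qquad u_j=v-v_j,\quad \tilde u_j=\sqrt{u_j^2+B_j^2},\quad w_j=\frac{\tilde u_j^{\,c}}{\tilde u_j^{\,c}+A_j^c}.$$

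Note that $|\Psi|\le2N$.

**Lemma 6.** *For every real $\eta>0$ there is a real $C$ with the following property. If $i$ is near $p$, $\gamma=\gamma(p)$, and $a\in\mathbb K$ and $b\in\mathbb K^n$ are $o(|\gamma|+B_i)$, then*

$$|\gamma|\le C\Big(a+\Psi_v(f(p))\,\gamma\cdot(\gamma-b)\Big)+\eta B_i .$$

*Proof.* The $j$th term of $\Psi_v$ is

$$\frac{B_j^2(1+w_j)+c\,u_j^2w_j(1-w_j)}{\tilde u_j^3},$$

which lies in $(0,2/\tilde u_j]$. At $v=f(p)$ we have $B_i-B_j\preceq u_j$ for all $j$. So $B_i\preceq\tilde u_j$, and $\Psi_v\preceq1/B_i$.

Now take the index $j$ supplied by Lemma 5. If $|u_j|\ge B_j$, its term is $\succeq1/|\gamma|$. Otherwise its term is $\succeq1/B_j$, and $B_j\preceq B_i+|\gamma|$. Thus $\Psi_v\ge c_0/(|\gamma|+B_i)$ for a uniform real $c_0>0$.

The expression in parentheses is therefore at least

$$\frac{c_0|\gamma|^2}{2(|\gamma|+B_i)}-o(|\gamma|+B_i).$$

To finish, use $|\gamma|\le(1+1/\delta)|\gamma|^2/(|\gamma|+B_i)+\delta B_i$ with $\delta=\eta/3$. ∎

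## 3. Bounded solutions converge

In §§3–5, $F\in H[x_1,\dots,x_n]$. A *solution* is a germ $x(t)$ that satisfies $x'=\nabla F(t,x)$ and is bounded in norm by an element of $H$. We prove the following strengthening of Theorem 2.

**Theorem 2′.** *Every solution belongs to $H^n$.*

For $p\in H^n$ and $R\in H^{>0}$, the *change of frame* $w=(x-p)/R$ gives an equation of the same kind, with potential

$$\tilde F(w)=R^{-2}F(p+Rw)-R^{-1}p'\cdot w-\tfrac12R^\dagger|w|^2.\tag{3.1}$$

For a function $Y(t,x)$, write $\dot Y=\partial_tY+\nabla Y\cdot\nabla F$. For any test curve $p\in H^n$, the chain rule gives

$$\dot Y(p)=Y(p)'+\nabla Y(p)\cdot(\nabla F(p)-p').\tag{3.2}$$

We will prove inequalities on test curves and then transfer them to all real points.

**Proposition 7.** *A solution with $x=O(1)$ has finite length.*

*Proof.* After rescaling, $|x|\le1$. Choose $E\ni t$ as in (H2) containing the coefficients of $F$. Take $\kappa$ and $E_1$ from Lemma 3(b). Apply Lemma 5 over $E$ to $F$ on the unit ball. Put $B_j=\kappa$ and $L=\Psi(F)$.

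For $p\in E_1^n$ in the ball, $p$ and $L(p)$ are bounded and lie in $E_1$. So their derivatives are $o(\kappa)$. Identity (3.2) and Lemma 6 give

$$|\nabla F(p)|\le C\dot L(p)+\kappa.$$

This inequality is semialgebraic with parameters in $E_1$. By transfer it holds on the real unit ball for all large $t$. Integrate it along $x$, using that $L$ is bounded and $\kappa\in I$. ∎

## 4. Every solution has a leading term

**Proposition 8.** *If a solution $x$ is not eventually zero, then $x\sim h$ for some nonzero $h\in H^n$.*

The proof studies critical values on spheres, as [KMP] does.

*Proof.* Suppose there is no such $h$.

**Step 1: a cut.** Let $U_+=\{R\in H^{>0}:x=O(R)\}$ and $U_-=H^{>0}\setminus U_+$. For $R\in U_+$, Proposition 7 shows that $x/R$ converges. By our assumption the limit is zero:

$$x=o(R)\quad\text{for every }R\in U_+.\tag{4.1}$$

The set $U_-$ is nonempty. To see this, suppose that $x$ is smaller than every positive element of $H$, and put $b=\nabla F(t,0)$.

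- If $b\neq0$, then $x'\sim b$. Integration makes some coordinate of $x$ asymptotic to a nonzero element of $H$.
- If $b=0$, then $|x'|\le a|x|$ for some $a\in H$, so $|x|\ge c\exp(-\int a)$ with $c>0$.

Both conclusions are contradictions.

The sets $\Omega_\pm=\{R^\dagger:R\in U_\pm\}$ form a cut $\Omega_-<\Omega_+$ of $H$. Each side is stable under adding elements of $I$.

**Step 2: a generic radius.** Let $K$ be the germ field of the intervals straddling the cut $(U_-,U_+)$. Let $r$ be its variable and $D=r\,\partial/\partial r$.

No power $r^p$ with $p\in\mathbb Q^\times$ is $\asymp$ an element of $H$. Hence every nonzero element of $K$ is $\sim ar^p$ with $a\in H$ and $p\in\mathbb Q$. Moreover, every $u\in K\setminus H$ satisfies

$$u-b\sim ar^p\quad\text{for some }b\in H,\ a\in H^\times,\ p\in\mathbb Q^\times.\tag{4.2}$$

Indeed, $K$ is algebraic over $H(u)$, so some polynomial in $u$ has an order of growth not represented in $H$. Factoring it over the real closed field $H$ shows that some $u-b$ does too.

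Lemma 4 gives $Du\preceq u$ for all $u\in K$. With (4.2), this shows that a bounded $u$ satisfies $Du=0$ or $Du\preceq ar^p\prec1$ with $p\ne0$.

In polar coordinates $x=r\theta$, put $G(\theta)=r^{-2}F(r\theta)$. The equation becomes

$$\theta'=\gamma(\theta),\qquad r^\dagger=\rho(\theta),$$

where $\gamma$ is the spherical gradient of $G$ and $\rho=(2+r\partial_r)G$. Apply Lemma 5 over $K$ to $G$ on the sphere, and put $\rho_j=(2+D)v_j$. Then $\rho_i-\rho_j\preceq v_i-v_j$. For a unit vector $\theta\in K^n$ and an index $i$ near $\theta$,

$$\rho(\theta)-\rho_i=(2+D)\big(G(\theta)-v_i\big)-\gamma\cdot D\theta=O(\gamma).\tag{4.3}$$

**Step 3: inward and outward indices.** We now choose $\omega\in H$, $\kappa\in H^{>0}$ and a real closed subfield $K_0\subseteq K$. The subfield will contain $\mathbb R$, $r$, the coefficients of $F$, the elements $v_j,A_j,\rho_j,\omega,\kappa$, and their first derivatives. With $B_j=|\rho_j-\omega|+\kappa$, we require:

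- **(i)** $(\partial+\omega D)u\prec\kappa$ for all bounded $u\in K_0$.
- **(ii)** There are $b_\pm\in\Omega_\pm$ such that each index $j$ is either *inward*, meaning $\rho_j+B_j/2\le b_-$, or *outward*, meaning $\rho_j-B_j/2\ge b_+$.

A semialgebraic inequality holds at $r$ if it holds at points $R\in H$ arbitrarily close to the cut on one side. We verify (i) in this way, using

$$\big((\partial+\omega D)u\big)(R)=u(R)'+(\omega-R^\dagger)(Du)(R).\tag{4.4}$$

*Case 1: no dilation $y\mapsto b+\lambda(y-b)$, with $b\in H$ and real $\lambda>1$, preserves the cut $(\Omega_-,\Omega_+)$.*

By (4.2), any cut of $H$ realized in $K\setminus H$ is preserved by such a dilation. So some $b_j\in H$ lies weakly between $\rho_j$ and our cut. Dilation by $4/3$ about $b_j$ moves some point across the cut. This gives a straddling interval whose distance from $\rho_j$ is at least three times its length.

Let $[\omega,\omega+\kappa]$ be the intersection of these intervals. Then $\kappa\notin I$, and (ii) holds with $b_-=\omega$ and $b_+=\omega+\kappa$. For $R$ close to the cut, $|R^\dagger-\omega|\le2\kappa$. Since $u(R)'\in I$ and $Du\prec1$, (4.4) gives (i) with $K_0=K$.

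*Case 2: such a dilation exists.*

Changing frame by $\exp\int b$ at the outset, we may assume $b=0$. Take $\omega=0$. The cut $(\Omega_-,\Omega_+)$ is now an edge of a proper convex additive subgroup $\mathfrak a\supseteq I$. The element $r$ realizes an edge of the proper convex multiplicative subgroup $\mathfrak G=\{R>0:R^\dagger\in\mathfrak a\}$.

We claim that no element of $K$ realizes the upper edge of $\mathfrak a$. Otherwise some $ar^p$ does, with $a>0$ and $p\ne0$.

- Suppose $r^p<\mathfrak G$. Then $a>\mathfrak a$, so $A=\int a\succ1$. Since $a/A^2\in I$, we get $A^{-2}<r^p$. Hence $A>\mathfrak G$ and $A^{-1}<r^p$. But then $A^\dagger=a/A\in\mathfrak a$, a contradiction.
- Suppose $r^p>\mathfrak G$. Then $B^\dagger/a>\mathfrak G$ for every $B>\mathfrak G$. If $a\notin I$, this contradicts Lemma 3(a). If $a\in I$, put $A=\int_t^\infty a$. Since $aA^{-1/2}\in I$, we get $A\in\mathfrak G$. Lemma 3(a), applied to $a/A\notin I$, again gives a contradiction.

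By the claim, each $|\rho_j|$ is at most an element of $\mathfrak a$ or at least an element of $H$ above $\mathfrak a$. So (ii) holds for every positive $\kappa\in\mathfrak a$. It remains to arrange (i).

If $\mathfrak a\ne I$, take a positive $\kappa\in\mathfrak a\setminus I$ and $K_0=K$. For bounded $u$, we have $|Du|\le ar^p\le1$ near the cut, for some $p\neq0$. When $R\in\mathfrak G$ is close to the cut, so are $R^{1/2}$ and $R^2$, and $R\not\asymp1$. Evaluating $ar^p\le1$ at these two points gives

$$|(Du)(R)|\le\min(R^{p/2},R^{-p}).$$

Both terms in (4.4) are therefore integrable, which proves (i).

If $\mathfrak a=I$, choose $E\ni t$ as in (H2), containing the coefficients of $F$, such that the $v_j$ and $A_j$ are algebraic over $E(r)$. Take $\kappa$ and $E_1$ from Lemma 3(b), and let $K_0$ be the real closure of $E_1(r)$. Real constants $R$ come arbitrarily close to the cut. For such $R$ and bounded $u\in K_0$, we have $u(R)\in E_1$. So (4.4) equals $u(R)'\prec\kappa$, which proves (i).

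**Step 4: differential inequalities.** Let $\theta\in K_0^n$ be a unit vector, let $i$ be near $\theta$, and put $X=\partial+\rho(\theta)D$. By (i) and (4.3),

$$Xu=o(|\gamma|+B_i)\quad\text{for all bounded }u\in K_0.$$

The polar form of (3.2) is

$$\dot Y(\theta)=X(Y(\theta))+\nabla_\theta Y\cdot(\gamma-X\theta).$$

Apply it to $L=\Psi(G)$, built from our $B_j$. Lemma 6 and (4.3) give a real $C$ such that

$$|\rho(\theta)-\rho_i|\le C\dot L(\theta)+B_i/2\quad\text{whenever $i$ is near $\theta$.}\tag{4.5}$$

Equal values $v_j$ have the same type, inward or outward. Let $v_i<v_j$ be consecutive values of opposite types. By (ii),

$$v_j-v_i\succeq|\rho_j-\rho_i|\ge B_i/2+(b_+-b_-).\tag{4.6}$$

Fix $N+1$ distinct rationals $\lambda\in[1/3,2/3]$, and put $\varphi_\lambda=v_i+\lambda(v_j-v_i)$. If $G(\theta)=\varphi_\lambda$, then $i$ is near $\theta$, and $\gamma\succeq B_i$ by Lemma 5. Hence

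$$(G-\varphi_\lambda)^{\boldsymbol\cdot}=\gamma\cdot(\gamma-X\theta)>0\quad\text{on }\{G=\varphi_\lambda\}.\tag{4.7}$$

Statements (4.5)–(4.7) are semialgebraic over $K_0$, so they hold over $K$. They therefore hold for all large real $t$, all real unit vectors, and all radii in $[R_-(t),R_+(t)]$, for suitable $R_\pm\in U_\pm$.

**Step 5: the trajectory chooses a type.** We extend one barrier $\varphi_\lambda$ to the ball of radius $R_-$. In the frame $w=x/R_-$, the potential $\tilde F$ equals $G-R_-^\dagger/2$ on the unit sphere.

By (4.6), the $N+1$ levels $z_\lambda=\varphi_\lambda(R_-)-R_-^\dagger/2$ differ pairwise by nonintegrable germs. Lemma 5 gives $N$ values for $\tilde F$ on the unit ball. So some $z_\lambda$ is at nonintegrable distance from all of them. At each $w\in H^n$ in the ball with $\tilde F(w)=z_\lambda$, we then have $|\nabla\tilde F|\notin I$, and

$$(\tilde F-z_\lambda)^{\boldsymbol\cdot}=\nabla\tilde F\cdot(\nabla\tilde F-w')>0.$$

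This also transfers to real points.

Along the trajectory, consider the function equal to $\tilde F-z_\lambda$ when $|x|\le R_-$ and to $G-\varphi_\lambda$ when $|x|\ge R_-$. It is continuous, and at every late zero it passes strictly from negative to positive. So it eventually has constant nonzero sign.

Do this for each consecutive pair of opposite types. At all late times with $|x|\ge R_-$, the value $G$ lies on the same side of every barrier. It therefore always has a near index of one fixed type.

**Step 6: contradiction.** Suppose the type is inward. By (4.5), $(\log|x|)'\le b_-+C\dot L$ whenever $|x|\ge R_-$. Increase $b_-$ within $\Omega_-$ so that $b_-\ge R_-^\dagger$, and normalize $R=\exp\int b_-\in U_-$ so that $R\ge R_-$. Since $L$ is bounded, $|x|/R$ grows by at most a fixed factor during each excursion above $R_-$. So $x=O(R)$, contradicting $R\in U_-$.

Suppose the type is outward. Then $(\log|x|)'\ge b_+-C\dot L$ whenever $|x|\ge R_-$. Put $R=\exp\int b_+\in U_+$, so that $R/R_-$ is increasing. Since $|x|/R_-$ is unbounded, it exceeds $2e^{4NC}$ at some late time. From then on $|x|>R_-$, and $|x|/R$ is bounded below. This contradicts (4.1). ∎

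## 5. Proof of Theorem 2′

Suppose $x\notin H^n$. By Proposition 8 and (3.1), for every $q\in H^n$ the difference $x-q$ is asymptotic to a nonzero element of $H^n$. Put

$$\mathcal B_R=\{q\in H^n:x-q=O(R)\},\qquad \mathcal R=\{R\in H^{>0}:\mathcal B_R\ne\emptyset\}.$$

Subtracting a leading term shows that for each $R\in\mathcal R$ there is $R_1\prec R$ in $\mathcal R$. If $q\in\mathcal B_R$, then $\mathcal B_R=q+O(R)$. The sets $\mathcal B_R$, $R\in\mathcal R$, are nested and have empty intersection. "Small $R$" will mean sufficiently small in $\mathcal R$.

**Step 1: approximate solutions.** For each $R\in\mathcal R$ there is a point $q_R$ with

$$q_R\in\mathcal B_R,\qquad \nabla F(q_R)-q_R'\in IR\tag{5.1}$$

componentwise. To see this, take $p\in\mathcal B_R$ and a real $C$ with $|x-p|\le CR$. The solution $(x-p)/(CR)$ has finite length. So the minimum of $|\nabla\tilde F|$ on the unit ball, which is an element of $H$, is integrable. Let $w_0\in H^n$ attain it, and put $q_R=p+CRw_0$. The residual is $CR(\nabla\tilde F(w_0)-w_0')\in IR$.

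**Step 2: a generic point.** Choose a semialgebraic set $Z\subseteq H^n$ of least dimension $k$ that meets every $\mathcal B_R$, $R\in\mathcal R$. Then $k\ge1$.

Stratify $Z$ according to which coordinate projection has the largest Jacobian on its tangent space. One piece still meets every $\mathcal B_R$. So we may assume that $Z$ is a smooth graph $P(s)=(s,\zeta(s))$ over an open set $U\subseteq H^k$, with bounded derivative. Let $\pi$ be the projection to $H^k$.

By minimality, the frontier $\bar Z\setminus Z$ misses $\mathcal B_R$ for small $R$. Starting at a point of $Z\cap\mathcal B_R$, we can then lift any segment in $\pi\mathcal B_R$ to $Z$: the bounded slope keeps the lift in $\mathcal B_R$, so it never reaches the frontier. Thus $\pi\mathcal B_R\subseteq U$ and $P(\pi\mathcal B_R)\subseteq\mathcal B_R$.

By minimality again, every nowhere dense semialgebraic subset of $H^k$ misses some $\pi\mathcal B_R$. These convex sets therefore define a germ field $K$ of transcendence degree $k$ over $H$. Write $D_a=\partial/\partial s_a$ and $D=(D_1,\dots,D_k)$. For every $u\in K^\times$,

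$$Du\preceq u/R\ \text{ for some }R\in\mathcal R,\qquad u\sim u(s)\ \text{ for all close }s.\tag{5.2}$$

The first assertion is Lemma 4. The second follows from the mean value theorem on $\pi\mathcal B_{R_1}$ with $R_1\prec R$.

For small $R$, let $P(s_R)$ be a point of $\bar Z$ nearest to $q_R$. It lies in $Z\cap\mathcal B_R$. Then $q_R=P(s_R)+w_R$, where $w_R\preceq R$ is normal to $Z$. Our aim is the following.

**Claim.** *There is $W\in K^k$ such that, for every $R_*\in\mathcal R$, we have $s_R'-W(s_R)\in IR_*$ for arbitrarily small $R$.*

**Step 3: finitely many tangential velocities.** Regard $P$ as a point of $K^n$, and let $T$ be the span of the $D_aP$. For $w\in T^\perp$, write

$$\nabla F(P+w)-\partial P=\sum_bV_b(w)D_bP+\nu(w),\qquad \nu(w)\in T^\perp.$$

For a parameter $\omega\in K$, define

$$f(w)=F(P+w)-\partial P\cdot w-\tfrac12\omega|w|^2,$$

$$\Lambda_a(w)=\nabla F(P+w)\cdot D_aP-w\cdot\Big(\partial D_aP+\sum_bV_b(w)D_bD_aP\Big)-\tfrac12(D_a\omega)|w|^2.$$

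The gradient of $f$ on $T^\perp$ is $\nu(w)-\omega w$. Differentiating $w\cdot D_bP=0$ gives $D_aw\cdot D_bP=-w\cdot D_aD_bP$. Hence

$$D_a\big(f(w)\big)=\Lambda_a(w)+(\nu(w)-\omega w)\cdot D_aw.\tag{5.3}$$

Let $N$ be as in Lemma 5, and let $\Sigma(\omega,M)$ be the following statement.

> For each $m\in(0,M]$ there are $\Lambda^1,\dots,\Lambda^N\in K^k$ such that all $w\in T^\perp$ with $|w|\le m$ satisfy
> $$\min_j|\Lambda(w)-\Lambda^j|\le\frac mM\,|\nu(w)-\omega w|.$$

For fixed $\omega$, this condition is semialgebraic in $M$ and is preserved when $M$ decreases.

Put $\mathfrak m=\{u\in K:u\prec R\text{ for all }R\in\mathcal R\}$. We check $\Sigma(\omega,M)$ for positive $M\in\mathfrak m$. Lemma 5, applied on the ball of radius $m$ in $T^\perp$, gives values $v_j\in K$ with

$$\min_j|f(w)-v_j|\preceq m|\nu(w)-\omega w|.$$

Apply (5.2) to $f(w)-v_j$ and to $w$, and use (5.3). This gives $\min_j|\Lambda(w)-Dv_j|\preceq(m/R)|\nu(w)-\omega w|$ for some $R\in\mathcal R$. Since $M\prec R$, the vectors $\Lambda^j=Dv_j$ work.

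If $\mathfrak m\ne0$, the supremum of the admissible $M$ cannot lie in $\mathfrak m$, because $\mathfrak m$ is closed under doubling. Therefore

$$\text{if }\mathfrak m\neq0,\text{ then for each }\omega\in K,\ \Sigma(\omega,M)\text{ holds for some }M\in\mathcal R.\tag{5.4}$$

**Step 4: proof of the Claim.** In this step, elements of $K$ are evaluated at $s_R$ whenever they occur together with $w_R$ or $s_R'$.

Since $w_R/R$ is bounded, $w_R'\in R^\dagger w_R+IR$. So (5.1) gives

$$\nu(w_R)\in R^\dagger w_R+IR,\qquad V(w_R)\in s_R'+IR.$$

By (2.1) and (5.2), the large parenthesis in $\Lambda_a(w_R)$ differs from $\big(D_aP(s_R)\big)'$ by an integrable vector. Since $D_aP$ is bounded, the parenthesis is itself integrable.

Put $\beta_a=\partial P\cdot D_aP$. Let $\Gamma=(D_aP\cdot D_bP)$ be the Gram matrix, which has bounded inverse. Then

$$\Lambda(w_R)\in\beta+\Gamma s_R'-\tfrac12(D\omega)|w_R|^2+IR.\tag{5.5}$$

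We will choose $\omega$ and finitely many vectors $\Lambda^j$ so that, for each $R_*\in\mathcal R$ and all small $R$,

$$\min_j|\Lambda(w_R)-\Lambda^j|\in IR_*,\qquad |D\omega|(s_R)\,R^2\in IR_*.\tag{5.6}$$

This suffices. By (5.5), one of the vectors $\Gamma^{-1}(\Lambda^j-\beta)$ then has the property in the Claim for the given $R_*$. There are finitely many vectors, and the property becomes stronger as $R_*$ decreases. So one vector works for all $R_*$.

If $\mathfrak m=0$, take $\omega=0$ and the single vector $\Lambda(0)$. The error is at most $hR$ for a fixed $h\in H$. Since $\mathcal R=H^{>0}$ in this case, (5.6) holds.

Assume now that $\mathfrak m\ne0$. If $\Sigma(\omega,M)$ holds and $m\le M$ are both in $\mathcal R$, we obtain vectors $\Lambda^j$ for which the first quantity in (5.6) is, up to an element of $IR$,

$$O\Big(\frac mM\,|R^\dagger-\omega(s_R)|\,R\Big).\tag{5.7}$$

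Consider the proper convex subgroup $\mathfrak G=\{g\in H^{>0}:g\mathcal R=\mathcal R\}$.

*Case 1: some $g\in\mathfrak G$ is infinitesimal.* Lemma 3(a), with $a=|g^\dagger|$, gives $B>\mathfrak G$ and $g_1\in\mathfrak G$ with $B^\dagger\le|g'|g_1$. Choose a positive $m_0\in H\setminus\mathcal R$ with $Bm_0\in\mathcal R$. Put $\omega=m_0^\dagger$, so that $D\omega=0$, and take $m=M$ from (5.4).

For small $R$ we have $m_0\prec R\prec Bm_0$ and $g_1R\le R_*$. Hence $|R^\dagger-\omega|R\le|g'|R_*$, which proves (5.6).

*Case 2: no element of $\mathfrak G$ is infinitesimal.* For every positive $\varepsilon\prec1$ in $H$, all small $R_0\in\mathcal R$ satisfy $\varepsilon R_0\notin\mathcal R$. For such $R_0$, and all $R\prec R_0$ in $\mathcal R$,

$$R^\dagger\in\big((\varepsilon R_0)^\dagger,\ R_0^\dagger\big),\quad\text{an interval of length }|\varepsilon^\dagger|.\tag{5.8}$$

Consider the cut of $H$ whose upper side is $\{R^\dagger:R\in\mathcal R\}$.

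*Case 2a: some $\omega\in K$ realizes this cut.* Take this $\omega$, and $m=M$ from (5.4). Given $R_*$, choose $R_1\prec R_*$ in $\mathcal R$ and put $\varepsilon=R_1/R_*$.

The element $\omega$ also lies in the interval (5.8). So $|R^\dagger-\omega(s_R)|\le|\varepsilon^\dagger|$ for small $R$. Applying (5.2) to $\omega-R_0^\dagger$ gives $|D\omega|(s_R)\,R\preceq\varepsilon^\dagger$ for small $R$. Since $|\varepsilon^\dagger|R\le|\varepsilon'|R_*$ when $R\le R_1$, both parts of (5.6) follow.

*Case 2b: no element of $K$ realizes this cut.* We will take $\omega\in H$, so the term $D\omega$ in $\Lambda$ vanishes. With that term deleted, $\Sigma$ is semialgebraic over $K$ jointly in $(\omega,M)$.

The supremum of the admissible $M$, capped at a fixed element of $\mathcal R$, is thus a piecewise monotone function of $\omega$. Its breakpoints do not realize the cut, so it is monotone on a straddling closed interval with endpoints in $H$. Applying (5.4) at these two endpoints gives a single $M\in\mathcal R$ that works throughout the interval.

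Choose $m\in\mathcal R$ with $\varepsilon=m/M\prec1$. Then choose $R_0$ so small that (5.8) holds and $\omega=R_0^\dagger$ lies in the straddling interval. Expression (5.7) is now $O(\varepsilon\varepsilon^\dagger R)=O(\varepsilon'R)$, which lies in $IR$. This proves (5.6), and hence the Claim.

**Step 5: a forbidden extension.** The derivation $X=\partial+W\cdot D$ of $K$ extends that of $H$. Let $u\in K$ be bounded, and choose $R_*\in\mathcal R$ with $Du\preceq1/R_*$. By the Claim, for arbitrarily small $R$,

$$(Xu)(s_R)=u(s_R)'+Du(s_R)\cdot\big(W(s_R)-s_R'\big)\in I.$$

By (5.2), $Xu$ is bounded in absolute value by an element of $I$.

Now let $u\ne0$ and $u\not\asymp1$. By (5.2), $u=h(1+\varepsilon)$ with $h\in H$ and $\varepsilon\prec1$. Since $h^\dagger\notin I$,

$$Xu/u=h^\dagger+X\varepsilon/(1+\varepsilon)\sim h^\dagger.$$

Thus $u>\mathbb R$ implies $Xu>0$. Also, every $u\notin\mathbb R$ becomes $\not\asymp1$ after subtracting a suitable real number, so $Xu\ne0$. The constant field of $X$ is therefore $\mathbb R$.

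Now (H3) gives $K=H$, contradicting $k\ge1$. This proves Theorems 2′ and 2. ∎

## 6. Potential games

### Proof of Theorem 1(a)

Put $y_{ia}=\sqrt{x_{ia}}$, as in [Ak], and let

$$F(y)=\tfrac14\,\Phi(y^2)\Big(1+\sum_i(1-|y_i|^2)\Big).$$

On the product of unit spheres, $\partial F/\partial y_{ia}=\frac12y_{ia}(\partial_{ia}\Phi-\Phi)=\dot y_{ia}$. By Theorem 2′, every coordinate of every trajectory of (1.1) belongs to $H$. This proves (a), and $x(t)$ converges to some point $q$.

### The almost-sure statement in Theorem 1(b)

For each player, choose a reference action $0$ in the support of $q$. There are finitely many choices, so we fix one and consider the interior trajectories for which it is valid.

Index the $d=\dim\Delta$ other actions by $j=(i,a)$, and put $z_j=\log(x_{ia}/x_{i0})$. Then

$$\dot z_j=g_j(z):=\partial_{ia}\Phi-\partial_{i0}\Phi.$$

The field $g$ and each of its derivatives are bounded. Since $g_j$ does not depend on player $i$'s coordinates, the flow preserves Lebesgue measure in $z$. This fact is classical [Ho].

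It suffices to consider initial conditions in a fixed cube, so that $|z(T)|\le CT$ for $T\ge1$. Volume preservation and Fatou's lemma give the following principle.

> **(N)** If Borel sets $Y_T$ have volume tending to zero, then the set of initial conditions with $z(T)\in Y_T$ for all large $T$ is null.

We apply it for countably many choices of rational parameters.

**Step 1: the linearization is almost surely small.** Put

$$J(t)=Dg(z(t)),\qquad \Xi=\operatorname{diag}(x_j),\qquad \tilde J=\Xi^{1/2}J\Xi^{-1/2}.$$

Let $\lambda\in H$ be the largest absolute value of an entry of $\tilde J$. We show that, almost surely,

$$\lambda\le t^{-1+\varepsilon}\ \text{ eventually, for every }\varepsilon>0.\tag{6.1}$$

If this fails, then $\lambda\ge t^{-1+\varepsilon}$ eventually, for some rational $\varepsilon>0$, because $\lambda\in H$.

Let $Q$ be the Hessian of $\Phi$ in the affine coordinates $(x_j)$. Then $\tilde J=(\Xi^{1/2}Q\,\Xi^{1/2})\,\Pi$, where $\Pi$ is block diagonal with blocks $\mathrm{Id}-\sqrt{x_i}\sqrt{x_i}^{\,\top}$, the reference action being omitted. The eigenvalues of the $i$th block lie in $[x_{i0},1]$, so they are bounded away from zero. Thus $\tilde J$ is conjugate to a symmetric matrix by a bounded matrix with bounded inverse. For even $k$, it follows that $\operatorname{tr}J^k\succeq\lambda^k$.

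Let $g^{[k]}(z)$ be the $k$th time derivative of $z$, viewed as a function of the state. It is a polynomial in $x$. Its Jacobian $J_k$ along the trajectory satisfies $J_{k+1}=J_k'+J_kJ$. So $J_k-J^k$ is a sum of products $J^{(a_1)}\cdots J^{(a_l)}$ with $l<k$ and $l+\sum a_\mu=k$.

For bounded $h\in H$, repeated use of l'Hôpital's rule gives

$$h^{(a)}=O\big((|h|+t^{-k})t^{-a}\big),$$

because $(|h|+t^{-k})^\dagger=O(1/t)$. A cyclic product of entries of $J$ equals the corresponding product for $\tilde J$. Hence

$$\operatorname{tr}J_k=\operatorname{tr}J^k+O\Big(\sum_{l<k}\lambda^lt^{\,l-k}\Big)\succeq t^{-k+k\varepsilon}.$$

The same derivative estimate, applied to $\dot z$, gives $z^{(k)}=O(t^{1-k})$. So for all large $T$, some index $j$ satisfies

$$|g^{[k]}_j(z(T))|\le T^{2-k},\qquad |\partial_jg_j^{[k]}(z(T))|\ge T^{-k+k\varepsilon-1}.$$

On each line in direction $j$, the function $g_j^{[k]}$ is rational in $e^{z_j}$ of bounded degree. It therefore has boundedly many monotone pieces, and the two inequalities cut out a set of length $O(T^{3-k\varepsilon})$.

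Within $|z|\le CT$, they define a set of volume $O(T^{d+2-k\varepsilon})$. Take $k$ large and apply (N). This proves (6.1).

**Step 2: polynomially slow convergence has probability zero.** Suppose (6.1) holds and $\dot\Phi\ge t^{-m}$ eventually, for some integer $m$.

Let $S$ be the set of $j$ with $z_j\prec t^\varepsilon$ for every $\varepsilon>0$. For $j\in S$, we have $\log x_j\prec t^\varepsilon$ and $x_j^\dagger\prec t^{-1+\varepsilon}$. Each $z_j$ belongs to $H$ and is bounded above. So there is a rational $\beta>0$ with $x_j\le e^{-t^\beta}$ eventually, for all $j\notin S$.

Let $\psi$ be the replicator flow on the face spanned by $S$ and the reference actions, in coordinates $z_S$. It preserves volume and does not decrease $\Phi$.

Put $\ell=2(d+m+2)$. Choose a rational $\varepsilon>0$ with $\ell\varepsilon<\beta$ and $d\varepsilon\le1/2$. Set $U=T^{\ell\varepsilon}$, and for $T\le t\le T^\ell$ define

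$$\delta(t)=z_S(t)-\psi_{t-T}(z_S(T)),\qquad\tilde\delta=\Xi_S^{1/2}\delta.$$

Taylor's formula gives

$$\tilde\delta'=\Big(\tilde J_{SS}+\tfrac12\operatorname{diag}(x_j^\dagger)\Big)\tilde\delta+O\big(|\delta|^2+e^{-T^\beta}\big),\qquad|\delta|^2\le e^U|\tilde\delta|^2.$$

As long as $|\tilde\delta|\le e^{-2U}$, Grönwall's inequality yields $|\tilde\delta|\le CT^\ell e^{CU-T^\beta}$. This is $o(e^{-2U})$. So the bound persists on the whole interval, and $|\delta|\le e^{-U}$ there.

For all large $T$, the point $z_S(T)$ therefore lies in the set of $\zeta$ satisfying

$$|\psi_s\zeta|_\infty\le2U\quad(0\le s\le T^\ell-T),\qquad \Phi(\psi_1\zeta)-\Phi(\zeta)\ge T^{-m-1}.$$

Divide this set into $O(T^{m+1})$ slabs according to half-open intervals of $\Phi$-values of length $T^{-m-1}$. After one unit of time, a point has left its slab for good. So the images of a slab under $\psi_0,\psi_1,\dots,\psi_{\lfloor T^\ell-T\rfloor}$ are disjoint. They have equal volumes and lie in a cube of side $4U$. Each slab thus has volume $O(U^dT^{-\ell})$.

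The remaining coordinates contribute a factor $O(T^d)$. So $z(T)$ lies in a set of volume

$$O(T^{d+m+1+\ell\varepsilon d-\ell})=O(1/T).$$

By (N), these trajectories form a null set.

**Step 3: the limit is a plateau equilibrium.** Since $\dot\Phi\in H$, Steps 1 and 2 show that almost surely $\dot\Phi=O(t^{-m})$ for every $m$. We also have

$$|\dot x|^2\le\sum_{i,a}x_{ia}(\partial_{ia}\Phi-\Phi)^2=\dot\Phi.$$

So $x(t)-q=O(t^{-m})$ for every $m$. Writing $g_j(q)$ for the payoff difference at $q$, we get $z_j(t)=g_j(q)t+O(1)$.

It follows that $g_j(q)=0$ for used actions and $g_j(q)<0$ for unused ones. The unused actions decay exponentially.

Let $S$ now index the used nonreference actions. Suppose $\Phi$ is not constant on their face. Then some component of the vector field on that face is a nonzero polynomial in $x$. Its value at $z_S(T)$ is $O(T^{-m})$ for every $m$, and $z_S(T)$ stays bounded.

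In a bounded region, the set where a nonzero polynomial has absolute value at most $\delta$ has volume $O(\delta^c)$ for some $c>0$. So $z(T)$ lies in a set of volume $O(T^{d-cm})$. For large $m$, (N) excludes this possibility almost surely.

Thus $q$ is almost surely a plateau equilibrium. The velocity $\dot z_S$ is then bounded by a constant times the mass on unused actions, so convergence is exponential. ∎

## 7. Basins, invariants and computability

**Traps and openness.** Fix a face on which $\Phi$ is constant. Choose reference actions in it, and let $S$ index its other actions. We may assume that $\Phi$ is nonconstant on $\Delta$, so the face is proper.

Let $\hat g(z_S)$ be the vector of all $d$ payoff differences at the point of the face with coordinates $z_S$. Then $\hat g_j=0$ for $j\in S$. Put $\mu=\sum_{j\notin S}e^{z_j}$. There is a constant $C_0\ge1$, computable from $\Phi$, such that in the supremum norm $\hat g$ is $C_0$-Lipschitz and

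$$|g(z)-\hat g(z_S)|\le C_0\mu.$$

For rational $\alpha\in(0,1)$, define an open *trap* by

$$\max_{j\notin S}\hat g_j(z_S)<-3\alpha,\qquad \mu<\alpha^2/C_0^2.$$

Start in a trap. As long as $\dot z_j\le-\alpha$ for all $j\notin S$, we have $\mu(t)\le\mu(0)e^{-\alpha t}$. Meanwhile $z_S$ moves by at most $C_0\mu(0)/\alpha<\alpha/C_0$. These bounds imply $\dot z_j<-\alpha$, so they persist forever.

Every trajectory entering a trap therefore converges exponentially to a plateau equilibrium in the relative interior of that face. Conversely, every interior trajectory converging to a plateau equilibrium enters a trap. So the set of such initial conditions is open, which completes (b).

**Proof of (c).** On the open set of initial conditions entering a trap of the given face, define

$$\Theta(z(0))=\lim_{t\to\infty}\big[z(t)-t\,\hat g(z_S(t))\big].$$

The time derivative of the bracket is $O((1+t)e^{-\alpha t})$, so the limit exists.

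The field $g$ is rational in the $e^{z_j}$. Its denominators do not vanish when $z_S$ is close to a real point and $\sum_{j\notin S}|e^{z_j}|$ is small. Sufficiently far along the trajectory, the trap estimates therefore also apply to nearby complex solutions, with real parts in place of the $z_j$. Thus $\Theta$ is locally a uniform limit of holomorphic maps, and is analytic.

Each approximating map is a volume-preserving flow followed by a shear, so $\det D\Theta=1$. The limit equilibrium has coordinates $\Theta_S$, so it depends analytically on the initial condition.

In the coordinates $\Theta$, the flow is $\Theta\mapsto\Theta+t\,\hat g(\Theta_S)$. Fix $j_0\notin S$. The functions

$$\Theta_j\quad(j\in S),\qquad \frac{\Theta_j}{\hat g_j(\Theta_S)}-\frac{\Theta_{j_0}}{\hat g_{j_0}(\Theta_S)}\quad(j\notin S\cup\{j_0\})$$

are $d-1$ analytic invariants with independent differentials. The open sets belonging to different faces are disjoint, so these definitions combine. ∎

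**Proof of (d).** Fix a rational polynomial $W$ and a rational $\varepsilon>0$. Enumerate rational boxes in the interior of $\Delta$, integer times, traps and numerical precisions. Use validated numerical integration to certify two facts about a box:

1. Its image at the given time lies in the trap.
2. The limit value of $W$ is determined to within $\varepsilon$ on the box.

The second test is possible because, in a trap, the distance to the limit is at most a computable multiple of $\mu/\alpha$. The first test also identifies the support of the limit.

Every initial condition in the open set of (b) has a neighbourhood that is eventually certified. So the probability of the union of the certified boxes tends to $1$. Stop when it exceeds $1-\varepsilon$. This determines the required probabilities and expectation to within a computable multiple of $\varepsilon$. ∎

## 8. What remains open

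Theorem 2 covers polynomial potentials and semialgebraic test sets. It does not settle the finiteness conjecture for general analytic potentials and subanalytic sets.

Theorem 1 concerns continuous time. Its exponential rate is asymptotic, with constants depending on the game and the initial condition, and we give no running-time bound in (d). Transients of multiplicative weights in potential games can be exponentially long [APPS].
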